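# Log homotopy types, tame cohomology and the structure sheaf without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular noetherian scheme and its Riemann–Zariski space have the same cohomology of the structure sheaf, in every characteristic and without resolution of singularities. We deduce that the profinite homotopy type of a log regular scheme is the tame homotopy type of its trivial locus, with no restriction on primes. We also prove purity, homotopy invariance and finiteness for tame cohomology, acyclicity of $\mathcal O^+$ on rigid polydiscs, and agreement of the Zariski and cdh cohomology of $\mathcal O$ on regular schemes.

## 1. Introduction

Schemes are noetherian, except for limits and in §7.

Let $X$ be a log regular fs log scheme with trivial locus $U$. Carchedi, Scherotzke, Sibilla and Talpo [CSST] show that the natural definitions of its profinite homotopy type agree. We use the profinite shape $\widehat\Pi(X_{\text{két}})$ of the Kummer étale topos. Their Theorem B identifies it with the étale homotopy type of $U$ in characteristic zero, and in general after completion at a prime invertible on $X$.

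That comparison is false at a residue characteristic $p$. Over $\overline{\mathbb F}_p$, the group $H^1(-,\mathbb F_p)$ vanishes for $(\mathbb P^1,\infty)$ and is infinite for $\mathbb A^1$. The natural replacement for $U_{\text{ét}}$ is Hübner's tame site [Hü]. Its $p$-torsion cohomology involves all compactifications of $U$, including singular ones, and the basic theorems about it have been conditional on resolution of singularities. We remove this condition by proving a theorem on coherent cohomology.

If $U\subset Z$ is a schematically dense open, a *$U$-modification* is a proper map $Y\to Z$ which is an isomorphism over $U$ and in which $U$ is schematically dense. These form a cofiltered poset $M(Z,U)$.

**Theorem A.** *Let $X$ be a regular scheme and $U\subset X$ a dense open. For all $i$,*
$$H^i(X,\mathcal O_X)\xrightarrow{\ \sim\ }\varinjlim_{Y\in M(X,U)}H^i(Y,\mathcal O_Y).$$

For $X$ integral, shrinking $U$ identifies $H^i(X,\mathcal O)$ with the colimit over all proper birational models. Thus $H^i(-,\mathcal O)$ is a proper birational invariant of regular schemes, and $Rf_*\mathcal O=\mathcal O$ for every proper birational map $f$ between regular schemes.

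For a morphism $U\to S$, write $(U,S)_t$ for the tame site of $\operatorname{Spa}(U,S)$, and $H^*_t(U/S,-)$ for its cohomology.

**Theorem B.** *For every log regular scheme $X$ with trivial locus $U$, there is a natural equivalence of profinite spaces*
$$\widehat\Pi\big((U,X)_t\big)\simeq\widehat\Pi(X_{\text{két}}).$$
*If $X$ is proper over $S$, the left side is $\widehat\Pi((U,S)_t)$. In that case the full profinite homotopy type of $X$ depends only on the $S$-scheme $U$, and is functorial in $U$.*

By [CSST, Theorem A], this also computes the profinite étale homotopy type of the infinite root stack of $X$.

**Theorem C.** *Let $X$ be a regular scheme, separated and of finite type over a scheme $S$. Let $\mathcal L$ be a locally constant sheaf of finite abelian groups on $(X,S)_t$.*

1. *(Purity.) If $S$ has characteristic $p$ and $\mathcal L$ is $p$-primary, then $H^*_t(X/S,\mathcal L)\cong H^*_t(U/S,\mathcal L)$ for every dense open $U\subset X$.*
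2. *(Homotopy invariance.) For arbitrary $S$, we have $H^*_t(X/S,\mathcal L)\cong H^*_t(\mathbb A^1_X/S,\mathcal L)$ and $\widehat\Pi((\mathbb A^1_X,S)_t)\simeq\widehat\Pi((X,S)_t)$.*
3. *(Finiteness.) If $S$ is the spectrum of an algebraically closed field, every $H^i_t(X/S,\mathcal L)$ is finite.*

**Theorem D.**

1. *Let $K$ be a complete non-archimedean field and $\mathfrak X$ a smooth affine formal $K^\circ$-scheme. Then $H^i(\mathfrak X_\eta,\mathcal O^+)=0$ for $i>0$, in the analytic topology. In particular this holds for the closed unit polydisc.*
2. *For every regular scheme $X$, we have $H^*(X,\mathcal O)\cong H^*_{\mathrm{cdh}}(X,\mathcal O)$.*

### Previous results

For varieties in characteristic zero, Theorem A follows from Hironaka's work. Chatzistamatiou and Rülling proved proper birational invariance of $H^*(\mathcal O)$ for smooth varieties over a perfect field [CR1]. They proved $Rf_*\mathcal O=\mathcal O$ for projective birational maps of excellent regular schemes, and asked about proper maps [CR2]. Amazeen [Am] answered this for smooth schemes over an excellent Dedekind domain. These results compare regular schemes with each other, so they give Theorem A only where regular modifications are known to be cofinal.

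For singular $Y$, degree one is treated by Lodh (see [Am]) and Ishii–Yoshida [IY]. In degree two, vanishing fails even for normal Cohen–Macaulay $Y$ [IY]. These examples contradict the vanishing statement on which the general birational invariance claimed in [Ko] was based.

Assuming resolution, Hübner proved purity and homotopy invariance in characteristic $p$ [Hü]. Hübner and Schmidt transferred them to their algebraic tame site [HS]. They also predicted finiteness and proved it in dimension at most one. Merici compared tame and log étale $p$-torsion cohomology over a perfect field, again assuming resolution [Me]. Theorem C passes to the site of [HS] wherever their comparison theorem applies. We do not address their conjecture on Suslin homology.

Bartenwerfer and van der Put proved acyclicity on polydiscs for the sheaves $\{|f|<r\}$. The case of $\mathcal O^+$ is recorded as unknown in [MRS2].

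### Method and conventions

Regularity makes $\mathcal O_Y$ perfect over $X$, so a class on $Y$ has a trace on $X$. After blowing up $X$, we deform this perfect complex along a chain of rational curves to the structure sheaf of a section. The trace is constant along the deformation, and at the end it equals the original class. The deformation is a relative form of MacPherson's graph construction [Fu, §18.1], or of the Berthelot–Ogus décalage. The idea of comparing a trace with the diagonal comes from [CR1, CR2].

A *$U$-admissible blow-up* is one whose centre is disjoint from $U$. Such blow-ups are stable under composition, extend from open subschemes, and are cofinal in $M(Z,U)$ [St, Tag 081T]. We also use Raynaud–Gruson flattening [St, Tag 0815]: a coherent sheaf on a finite type $Z$-scheme which is flat over $U$ has flat strict transform after a $U$-admissible blow-up of $Z$.

## 2. Traces and the graph construction

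Fix a flat projective morphism $q:\bar P\to Z$, an open $P\subset\bar P$, a closed subscheme $Y\subset\bar P$ contained in $P$, and a class $u\in H^i(P,\mathcal O)$.

For a $Z$-scheme $T$, call a complex $\mathcal F$ on $\bar P_T$ *good* if it is bounded, its terms are coherent and $T$-flat, and it is exact outside $Y_T$. Termwise base change of a good complex computes derived base change and is again good.

For good $\mathcal F$, the complex $F=Rq_*\mathcal F$ is perfect and commutes with base change. It is also the direct image of $\mathcal F|_{P_T}$. Hence multiplication by $u:\mathcal O\to\mathcal O[i]$ induces a map $F\to F[i]$. Let
$$\tau(\mathcal F)\in H^i(T,\mathcal O_T)$$
be its trace. We need three properties.

* **(T1)** $\tau(\mathcal F)$ depends only on the quasi-isomorphism class of $\mathcal F$.
* **(T2)** $\tau$ commutes with base change in $T$. This follows from naturality of Tor-independent base change for the flat map $P_T\to T$.
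* **(T3)** If $s:T\to Y_T$ is a section, then $\tau(s_*\mathcal O_T)=s^*u$. This is the projection formula.

**Proposition 2.1.** *Suppose $Y\to Z$ is an isomorphism over a schematically dense open $U$. Let $\mathcal E$ be a good complex of vector bundles on $\bar P$, in degrees $\le0$. Assume that $\mathcal H^0(\mathcal E)=\mathcal O_Y$ and that $\mathcal E_U$ resolves $\mathcal O_{Y_U}$. Then there are a $U$-admissible blow-up $T\to Z$ and a $Z$-morphism $s:T\to Y$ such that*
$$s^*u=\tau(\mathcal E)|_T .$$

We first construct the base of the deformation. Let $t$ be the coordinate on $\mathbb A^1$.

**Lemma 2.2.** *Let $\mathcal O_T=L_0\supset L_1\supset\dots\supset L_N$ be invertible ideals on a scheme $T$. There are a map $W\to\mathbb A^1_T$, which is an isomorphism outside $V(L_N,t)$, and a lift $\sigma:T\to W$ of the zero section, such that:*

1. *$t$ is a nonzerodivisor on $W$, and each ideal $(L_k,t)\mathcal O_W$ is invertible;*
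2. *$H^i(W,\mathcal O)\to H^i(W[1/t],\mathcal O)$ is injective for all $i$.*

*Proof.* Put $W_0=\mathbb A^1_T$, let $W_k$ be the blow-up of $(L_k,t)\mathcal O_{W_{k-1}}$, and put $W=W_N$. This gives (1).

Locally on $T$, write $L_k=(b_k)$. We show by induction that $W_k$ is the union of the affine line $C_k=\operatorname{Spec}\mathcal O_T[t/b_k]$ and an open on which $t$ divides $b_k$. On the second open of $W_{k-1}$, the ideal to be blown up is $(t)$, so nothing changes. On $C_{k-1}$ it is $b_{k-1}\cdot(b_k/b_{k-1},\,t/b_{k-1})$. Its blow-up is the Cartier divisor
$$(b_k/b_{k-1})\,x_1=(t/b_{k-1})\,x_0$$
in $\mathbb P^1_{C_{k-1}}$, whose two standard charts have the required form.

The resolution $\mathcal O(-1)\to\mathcal O$ of this divisor shows that the derived direct image of $\mathcal O_{W_k}$ is $\mathcal O_{W_{k-1}}$. So the map in (2) is the inclusion
$$H^i(T,\mathcal O)[t]\subset H^i(T,\mathcal O)[t,t^{-1}].$$
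The sections $t/b_N=0$ of the charts $C_N$ glue to give $\sigma$. ∎

*Proof of Proposition 2.1.* We may assume that $Z$ is connected.

**Step 1: Quot schemes.** Let $Q_j$ be the Quot scheme of quotients of $\mathcal E^j\oplus\mathcal E^{j+1}$ with the Hilbert polynomial of $\mathcal E^{j+1}$. Choose $m$ so large that the following hold.

* The sheaves $E^j=q_*\mathcal E^j(m)$ are vector bundles commuting with base change.
* The complex $E^\bullet|_U$ resolves the line bundle $q_*\mathcal O_{Y_U}(m)$.
* Twisting by $m$ and pushing forward embeds $Q_j$ as a closed subscheme of a Grassmannian $\mathrm{Gr}_j$ of quotients of $E^j\oplus E^{j+1}$ [Gr].

**Step 2: the blow-up $T$.** Over $U$, the map $d:E^j\to E^{j+1}$ has locally free cokernel. Its rank $r_j$ is determined by the ranks of the terms of $E^\bullet$, and so is constant. Let $I_{j,k}$ be its ideal of $k\times k$ minors. This is the unit ideal on $U$ for $k\le r_j$. It is zero for $k>r_j$, by schematic density.

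Choose a $U$-admissible blow-up $T$ which admits a map $s:T\to Y$ and makes every $I_{j,k}$ with $k\le r_j$ invertible. Locally on $T$, each $d$ is then diagonal in suitable bases of its source and target. Its nonzero entries $a_1,\dots,a_{r_j}$ generate the invertible ideals
$$J_{j,k}=I_{j,k}I_{j,k-1}^{-1}.$$
Indeed, over a local ring one entry $a$ generates the ideal of entries. Row and column operations give $d=a(1\oplus d')$. The ideals of minors satisfy $I_k(d)=a^kI_{k-1}(d')$, and we continue with $d'$.

Blow up further so that all pairwise sums of the $J_{j,k}$ are invertible. At each point these ideals are now totally ordered. List them, with repetitions, as $J_1,\dots,J_N$, and put
$$L_k=\sum_{|\Sigma|=k}\ \bigcap_{l\in\Sigma}J_l\qquad(1\le k\le N).$$
At each point, $L_1\supset\dots\supset L_N$ is the same list in decreasing order. So the $L_k$ are invertible, and are trivial over $U$. Take $W$ and $\sigma$ from Lemma 2.2. Note that $W_U=\mathbb A^1_U$.

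**Step 3: the deformation.** Over $W[1/t]$, the surjection
$$(d,-t):\mathcal E^j\oplus\mathcal E^{j+1}\to\mathcal E^{j+1}$$
defines a map to $Q_j$. Locally on $T$, the corresponding map $E^j\oplus E^{j+1}\to E^{j+1}$ is a direct sum of maps of the forms
$$(a_k,-t):\mathcal O^2\to\mathcal O,\qquad -t:\mathcal O\to\mathcal O,\qquad \mathcal O\to0 .$$
Its image is therefore locally free on $W$. This extends the map $W[1/t]\to\mathrm{Gr}_j$ to $W$. The extension factors through $Q_j$, because $W[1/t]$ is schematically dense.

We obtain a subsheaf $\mathcal G^j\subset\mathcal E^j_W\oplus\mathcal E^{j+1}_W$ with $W$-flat quotient. In particular $\mathcal G^j$ is $W$-flat. Flat sheaves have no $t$-torsion, so
$$\mathcal G^j=\{(x,y): dx=ty\}.$$
For such a pair, $t\,dy=0$, hence $dy=0$. Thus $\partial(x,y)=(y,0)$ makes $\mathcal G$ a complex.

This complex is good. Indeed, a cycle has the form $(x,0)$ with $dx=0$. Outside $Y_W$ we can locally write $x=dz$, and then $(x,0)=\partial(tz,x)$.

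Over $W[1/t]$, the maps $x\mapsto t^{-j}(x,dx/t)$ give an isomorphism $\mathcal E\cong\mathcal G$. By (T1), (T2) and Lemma 2.2(2),
$$\tau(\mathcal G)=\tau(\mathcal E)|_W. \tag{2.1}$$

**Step 4: restriction to $\sigma$.** Let $\mathcal Z^j$ and $\mathcal B^j$ be the cycles and boundaries of $\mathcal E_U$. Since the quotient by $\mathcal G^j$ is flat, $\sigma^*\mathcal G^j$ is a subsheaf of $\mathcal E_T^j\oplus\mathcal E_T^{j+1}$ with $T$-flat quotient.

Over $U$, this subsheaf consists of the constant terms of polynomial solutions of $dx=ty$. Writing $x=\sum x_nt^n$, these are the pairs $(x_0,dx_1)$ with $dx_0=0$. So over $U$ it equals $\mathcal Z^j\oplus\mathcal B^{j+1}$.

A $T$-flat coherent sheaf has no nonzero section supported over $T\setminus U$. It follows that
$$\sigma^*\mathcal G^j=\widetilde{\mathcal Z}^j\oplus\widetilde{\mathcal B}^{j+1},$$
where a tilde denotes the largest subsheaf of the corresponding term of $\mathcal E_T$ with the given restriction over $U$. The differential is $(x,y)\mapsto(y,0)$, so
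$$\mathcal H^j(\sigma^*\mathcal G)=\widetilde{\mathcal Z}^j/\widetilde{\mathcal B}^j.$$

This is zero for $j\ne0$. For $j=0$ it is $\mathcal O_{Y_T}$ modulo the sections vanishing over $U$. That is the structure sheaf of the schematic closure of $Y_U$ in $Y_T$, which is the graph of $s$. By (T1) and (T3), $\tau(\sigma^*\mathcal G)=s^*u$. Pulling (2.1) back along $\sigma$ finishes the proof. ∎

## 3. Proof of Theorem A

To handle singular compactifications, we prove a relative statement. Theorem A is the case $Z=B=X$.

**Theorem 3.1.** *Let $X$ be a regular, schematically dense open of a scheme $B$. Let $Z\to B$ be smooth of finite type, and let $U\subset Z_X$ be a dense open. Then*
$$\varinjlim_{B'\in M(B,X)}H^i(Z_{B'},\mathcal O)\xrightarrow{\ \sim\ }\varinjlim_{Y\in M(Z,U)}H^i(Y,\mathcal O).$$

The map exists because, by flatness, each $Z_{B'}$ is a $U$-modification of $Z$.

**Lemma 3.2.** *Let $Z$ be affine, $Y\subset\mathbb P^n_Z$ closed, and $\alpha\in H^i(Y,\mathcal O)$. There are a smooth projective $Z$-scheme $\bar P$, a closed immersion $Y\subset\bar P$, and an open neighbourhood $P$ of $Y$, such that $\alpha$ extends to a class $u\in H^i(P,\mathcal O)$.*

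*Proof.* Put $\mathcal V_0=\mathcal O_{\mathbb P^n}$. Define vector bundles inductively by
$$0\to\mathcal V_k\xrightarrow{(x_0^m,\dots,x_n^m)}\mathcal V_k(m)^{n+1}\to\mathcal V_{k+1}\to0,$$
where $m$ is so large that $\mathcal V_k(m)|_Y$ has no higher cohomology. These sequences stay exact after any pullback. The iterated connecting map $H^0(Y,\mathcal V_i|_Y)\to H^i(Y,\mathcal O)$ is surjective, so $\alpha$ is the image of a section $\xi$.

Let $P$ be the total space of $\mathcal V_i$, and $\bar P$ its projective completion. Embed $Y$ by $\xi$. Let $u$ be the image of the tautological section of $\mathcal V_i|_P$ under the iterated connecting map on $P$. Then $u|_Y=\alpha$. ∎

**Lemma 3.3.** *In Theorem 3.1, suppose $Z$ is affine. Let $Y\to Z$ be a $U$-admissible blow-up and $\alpha\in H^i(Y,\mathcal O)$. There are $B'\in M(B,X)$, a class $\beta\in H^i(Z_{B'},\mathcal O)$, and a $U$-admissible blow-up $T\to Z_{B'}$ dominating $Y$, such that $\alpha|_T=\beta|_T$.*

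*Proof.* Choose $\bar P,P,u$ by Lemma 3.2. Since $\bar P_X$ is regular, $\mathcal O_Y$ is perfect there. So there is an exact sequence
$$0\to\mathcal K\to\mathcal F^{-N}\to\dots\to\mathcal F^0\to\mathcal O_Y\to0,\qquad N\ge1,$$
with the $\mathcal F^j$ vector bundles on $\bar P$, and $\mathcal K$ locally free on $\bar P_X$. The sheaf $\mathcal K$ is automatically locally free outside $Y$.

Choose an $X$-admissible blow-up $B'$ such that the strict transform $\mathcal K'$ is $B'$-flat. Where $\mathcal K$ is locally free, $\mathcal K'$ is just its pullback. The map $\mathcal K_{B'}\to\mathcal F^{-N}_{B'}$ factors through $\mathcal K'$, since its target is $B'$-flat.

The sheaf $\mathcal K'$ has a finite resolution by vector bundles. Indeed, $\bar P_{B'}$ is projective over the affine scheme $Z$, so resolutions by vector bundles exist. The syzygies are $B'$-flat. As $\bar P_{B'}\to B'$ is smooth, a high syzygy is locally free on every fibre, and hence locally free.

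Splice this resolution with $\mathcal F^\bullet_{B'}$. The resulting complex $\mathcal E$ has $\mathcal H^0(\mathcal E)=\mathcal O_{Y_{B'}}$, is exact outside $Y_{B'}$, and is a resolution over $X$. Apply Proposition 2.1 over $Z_{B'}$ and take $\beta=\tau(\mathcal E)$. ∎

*Proof of Theorem 3.1.* Form the limits of ringed spaces $\mathfrak Y=\varprojlim Y$ and $\mathfrak Z=\varprojlim Z_{B'}$, and let $\pi:\mathfrak Y\to\mathfrak Z$ be the natural map. The cohomology of a quasi-compact open in such a limit is the colimit of the cohomology at finite levels [St, Tag 0A37]. So it suffices to prove $\mathcal O_{\mathfrak Z}\simeq R\pi_*\mathcal O_{\mathfrak Y}$. Injectivity in degree zero follows from schematic density.

A germ of $R^i\pi_*\mathcal O$ at a point $z$ is represented by a class on an admissible blow-up of an affine open $Z_1\subset Z_{B_1}$ containing the image of $z$. Apply Lemma 3.3 to $Z_1\to B_1$ and $U\cap Z_1$, and extend the resulting blow-up $T$ to all of $Z_{B'}$. This shows that the germ comes from a class in $H^i(\mathfrak N,\mathcal O_{\mathfrak Z})$, for a neighbourhood $\mathfrak N$ of $z$. For $i=0$ this proves surjectivity. For $i>0$ such a class vanishes locally, so the germ is zero. ∎

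## 4. The tame site

We recall the definitions from [Hü]. A point of $\operatorname{Spa}(U,S)$ consists of a point $x\in U$, a valuation ring $V$ of $k(x)$, and a compatible map $\operatorname{Spec}V\to S$. If $U\to S$ factors through a proper $S$-scheme $Y$, then $\operatorname{Spa}(U,Y)=\operatorname{Spa}(U,S)$.

A finite separable extension of valued fields is *tame* if the extension of strict henselizations has degree prime to the residue characteristic exponent. The tame site consists of the étale maps of adic spaces which are tame at every point, with surjective families as covers. Over an affinoid $\operatorname{Spa}(A,A^+)$, every object is covered by affinoids $\operatorname{Spa}(D,D^+)$. Here $D$ is étale over $A$, and $D^+$ is the integral closure of a finitely generated $A^+$-subalgebra. The tame locus of an étale map is open [Hü, Cor. 4.4].

There are morphisms of topoi
$$U_{\text{ét}}\xrightarrow{\ \iota\ }(U,S)_t\xrightarrow{\ c_S\ }S_{\text{ét}}.$$
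They are defined by $\operatorname{Spa}(U',S')\mapsto U'$, the locus of trivial valuations, and by $N\mapsto\operatorname{Spa}(U_N,N)$. Call a finite étale cover $U'\to U$ *tame over $S$* if $\operatorname{Spa}(U',S)\to\operatorname{Spa}(U,S)$ is tame.

The next lemma is essentially in [Hü].

**Lemma 4.1.**

1. *The functor $\iota^*$ identifies finite locally constant sheaves on $(U,S)_t$ with finite étale covers of $U$ that are tame over $S$.*
2. *If the prime $\ell$ is invertible on $S$, then $R\iota_*\mathbb F_\ell=\mathbb F_\ell$.*

*Proof.* Every point is a specialization of the trivial valuation with the same support. So $\operatorname{Spa}(U',S')$ and $U'$ have the same open and closed subsets, and $\iota_*$ preserves constant sheaves. Hence $\mathcal L=\iota_*\iota^*\mathcal L$ for locally constant $\mathcal L$, which gives full faithfulness in (1). A finite étale cover split by a tame covering is tame. Conversely, a tame cover of degree $n$ is split by the complement of the diagonals in its $n$-fold fibre product. This proves (1).

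For (2), take a positive degree étale class on $U'$ and a point $(x,V)$ of $\operatorname{Spa}(U',S')$. The absolute Galois group of the maximal tame extension of the henselization of $k(x)$ has order prime to $\ell$. So the class dies over a finite extension of $k(x)$ which is tame at some extension of $V$. It then dies on an étale $U'$-scheme having a point with this residue field. Openness of the tame locus gives a tame neighbourhood on which it dies. ∎

We use the profinite Whitehead theorem [AM, Theorem 4.3], in the following form obtained by induction on Postnikov towers.

**(W)** A morphism of topoi is a profinite shape equivalence if it induces an equivalence on finite locally constant sheaves of sets, and isomorphisms on the cohomology of finite locally constant abelian sheaves.

We also need the local rings of relative Riemann–Zariski spaces; compare [Te].

**Lemma 4.2.** *Let $O$ be a local ring of $\varprojlim_{M(Z,U)}Y$. Let $f\in O$ be a local equation of a Cartier divisor with support $Y\setminus U$, for some $Y$. Then $O[1/f]$ is local, its maximal ideal $\mathfrak p$ lies in $O$, and $O/\mathfrak p$ is a valuation ring of $O[1/f]/\mathfrak p$. The same holds for the strict henselization $R$ of $O$, with the ideal $\mathfrak pR$. Moreover $R[1/f]$ is henselian.*

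*Proof.* This is clear if $f$ is a unit. Otherwise put $\mathfrak p=\bigcap_n f^nO$. Since $f$ is a nonzerodivisor, $f\mathfrak p=\mathfrak p$, so $\mathfrak p$ is a proper ideal of $O[1/f]$.

Every finitely generated ideal of $O$ containing a power of $f$ is principal, since it can be blown up. If $a\notin f^nO$, it follows that $(a,f^n)=(a)$. So every element outside $\mathfrak p$ divides a power of $f$, and of any two such elements one divides the other. This proves the first assertion.

The ideal $\mathfrak pR$ is again an ideal of $R[1/f]$. The quotient $R/\mathfrak pR=(O/\mathfrak p)^{\mathrm{sh}}$ is a valuation ring with the same value group as $O/\mathfrak p$, so inverting $f$ gives its fraction field. The pair $(R,\mathfrak pR)$ is henselian. This property depends only on the ideal as a nonunital ring [St, Tag 09XI], so $(R[1/f],\mathfrak pR)$ is henselian too. ∎

A *compactification* of $U$ over $S$ is a proper $S$-scheme containing $U$ as a schematically dense open. In characteristic $p$, the next result is close to [MRS1, Theorem 7.2]. The form below also applies in mixed characteristic.

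**Proposition 4.3.** *Let $U\to S$ be separated of finite type, and let $\bar s$ be a geometric point of $S$ of characteristic $p>0$. Then, functorially in $U$,*
$$\varinjlim_Y H^i(Y_{\bar s},\mathbb F_p)\xrightarrow{\ \sim\ }(R^ic_{S*}\mathbb F_p)_{\bar s},$$
*where $Y$ runs over the compactifications of $U$ over $S$.*

*Proof.* By proper base change, the right side is $H^i(Y_{\bar s},Rc_{Y*}\mathbb F_p)$ for every $Y$. Fix $b$, and let $\mathcal F_Y$ be the $b$-th cohomology sheaf of the cone of $\mathbb F_p\to Rc_{Y*}\mathbb F_p$, restricted to $Y_{\bar s}$. It suffices to show that $\varinjlim H^*(Y_{\bar s},\mathcal F_Y)=0$.

We claim it is enough to show that $\varinjlim(\mathcal F_Y)_{\bar y}=0$ for every compatible system $\bar y$ of geometric points. Any class comes from a constructible subsheaf $\mathcal G\subset\mathcal F_Y$. For $g:Y'\to Y$, the locus where $g^*\mathcal G\to\mathcal F_{Y'}$ is nonzero is constructible. If the stalk condition holds, these loci have empty inverse limit. By compactness of the constructible topology one of them is empty, and the class dies there.

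Fix $\bar y$, and take $R$ and $f$ as in Lemma 4.2. Put $V=R/\mathfrak pR$ and $\kappa=\operatorname{Frac}V$. Then $V$ is strictly henselian of residue characteristic $p$. We have $R=\varinjlim\mathcal O(N)$, where $N$ runs over the affine étale neighbourhoods of $\bar y$ in all the $Y$. We must compute
$$\varinjlim_N H^b_t(N[1/f]/N,\mathbb F_p).$$
For $b=0$ this is $\mathbb F_p$, since $R[1/f]$ is local.

Let $\beta$ be a class of degree $b>0$ at level $N$. The valued field $(\kappa,V)$ defines a point of $\operatorname{Spa}(N[1/f],N)$. Choose a tame affinoid neighbourhood $\operatorname{Spa}(D,D^+)$ of this point on which $\beta$ vanishes. Say $D^+$ is the integral closure of $\mathcal O(N)[g_1,\dots,g_r]$.

Then $D\otimes_{\mathcal O(N)}\kappa$ has a field factor $L$, tame over $\kappa$, whose valuation ring contains the $g_j$. As $V$ is strictly henselian, $n=[L:\kappa]$ is prime to $p$, and the images of the $g_j$ are integral over $V$. As $R[1/f]$ is henselian, $L$ lifts to a factor $F$ of $D\otimes_{\mathcal O(N)}R$ which is finite étale of degree $n$ over $R[1/f]$.

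The characteristic polynomial of $g_j$ on $F$ reduces to a polynomial over $V$. Its coefficients therefore lie in $R$, which is the preimage of $V$ in $R[1/f]$. So each $g_j\in F$ is integral over $R$.

These facts descend to some level $N'$. We get a factor $F'$ of $D\otimes_{\mathcal O(N)}\mathcal O(N')$, finite étale of degree $n$ over $N'[1/f]$, in which the $g_j$ are integral over $\mathcal O(N')$. Then $\operatorname{Spa}(\operatorname{Spec}F',N')$ is open in the base change of $\operatorname{Spa}(D,D^+)$. It is thus a finite tame cover of degree $n$ which kills $\beta$. The transfer gives $n\beta|_{N'}=0$, so $\beta|_{N'}=0$. ∎

**Lemma 4.4.** *Let $S$ be affine, with $\bar s$ as above. Consider a map between two cofiltered systems of proper $S$-schemes. Suppose that $p$ is zero on all these schemes, or is a nonzerodivisor on all of them. If the map induces an isomorphism on $\varinjlim H^*(-,\mathcal O)$, it induces one on $\varinjlim H^*((-)_{\bar s},\mathbb F_p)$.*

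*Proof.* By flat base change we may replace $S$ by its strict henselization at $\bar s$. The hypothesis on $p$ gives an isomorphism on $\varinjlim H^*(-,\mathcal O/p)$. The Artin–Schreier sequence then gives one on the $\mathbb F_p$-cohomology of the reductions modulo $p$. Now apply proper base change. ∎

## 5. Proof of Theorem B

We use three known facts about a log regular scheme $X$ with trivial locus $U$.

* **(L1)** $X$ is normal. Étale locally, it has a regular $U$-modification $f:\widetilde X\to X$ with $Rf_*\mathcal O=\mathcal O$ [Ka, (4.1), (10.4), (11.3)].
* **(L2)** For $j:U_{\text{ét}}\to X_{\text{két}}$ and $\ell$ invertible on $X$, we have $Rj_*\mathbb F_\ell=\mathbb F_\ell$ (Fujiwara–Kato; [Il, Theorem 7.4]).
* **(L3)** Finite Kummer étale covers of $X$ are equivalent to finite étale covers of $U$ that are tamely ramified at the generic points of $X\setminus U$ (Fujiwara–Kato, Mochizuki; [Il, Theorem 7.6]).

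Let $X'\to X$ be Kummer étale. Then $X'$ is log regular, with trivial locus $U'=U\times_XX'$. Étale locally, $X'$ is a standard Kummer cover, obtained by extracting roots of invertible order. So $\operatorname{Spa}(U',X')\to\operatorname{Spa}(U,X)$ is tame.

The functor $X'\mapsto\operatorname{Spa}(U',X')$ preserves coverings, because valuations lift along étale coverings and along finite surjections. It preserves fibre products, because the fs fibre product is finite over the ordinary one and agrees with it over $U$. It therefore defines
$$\nu:(U,X)_t\to X_{\text{két}},\qquad \nu\circ\iota=j.$$
We verify the hypotheses of (W).

A finite Kummer étale cover restricts to a cover of $U$ that is tame over $X$. A cover tame over $X$ is in particular tame at the generic points of $X\setminus U$. So (L3) and Lemma 4.1(1) give the equivalence on finite locally constant sheaves.

For cohomology, we show that $\mathcal L\simeq R\nu_*\nu^*\mathcal L$ for finite locally constant $\mathcal L$. This is local on $X_{\text{két}}$, so by dévissage we may take $\mathcal L=\mathbb F_\ell$. In degree zero it follows from the normality of each $X'$.

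It remains to show that a class in $H^b_t(U'/X',\mathbb F_\ell)$, with $b>0$, dies on a Kummer étale neighbourhood of any geometric point $\bar x$ of $X'$. If $\bar x$ has characteristic different from $\ell$, we may assume $\ell$ invertible. Then Lemma 4.1(2) and (L2) give $R\nu_*\mathbb F_\ell=Rj_*\mathbb F_\ell=\mathbb F_\ell$.

Suppose $\bar x$ has characteristic $\ell=p$. We may assume that $X'$ is affine and connected, and has a modification $\widetilde X$ as in (L1). Theorem A for $\widetilde X$ gives
$$\varinjlim_{Y\in M(X',U')}H^*(Y,\mathcal O)=H^*(\widetilde X,\mathcal O)=H^*(X',\mathcal O).$$
By Proposition 4.3 and Lemma 4.4,
$$(R^bc_{X'*}\mathbb F_p)_{\bar x}=\varinjlim_YH^b(Y_{\bar x},\mathbb F_p)=H^b(\bar x,\mathbb F_p)=0 .$$
So the class dies on an ordinary étale neighbourhood of $\bar x$. ∎

## 6. Proof of Theorem C

We may assume $X$ is connected. By Lemma 4.1, $\mathcal L$ becomes constant on a finite Galois cover which is tame over $S$, and this cover is again regular. The Hochschild–Serre spectral sequence and dévissage reduce all the cohomological assertions to $\mathcal L=\mathbb F_\ell$ with $\ell$ prime.

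For (1) and (2), it suffices to compare the stalks of $Rc_{S*}\mathbb F_\ell$. So we take $S$ affine and choose a Nagata compactification $B$ of $X$ over $S$.

**Purity.** Apply Theorem 3.1 with $Z=B$, then Lemma 4.4 and Proposition 4.3.

**Homotopy invariance.** Where $\ell$ is invertible, use Lemma 4.1(2) and the homotopy invariance of étale cohomology. At a point $\bar s$ of characteristic $\ell=p$, apply Theorem 3.1 with $Z=\mathbb P^1_B$ and $U=\mathbb A^1_X$. Since $H^*(\mathbb P^1_{B'},\mathcal O)=H^*(B',\mathcal O)$, the compactifications of $\mathbb A^1_X$ and those of $X$ have the same $\varinjlim H^*(-,\mathcal O)$. Lemma 4.4 and Proposition 4.3 finish the cohomological assertion.

By (W), it remains to compare finite tame covers. Pullback from $X$ is fully faithful, since the fibres of $\mathbb A^1_X\to X$ are geometrically connected. Let $U'\to\mathbb A^1_X$ be tame over $S$, and let $K$ be the function field of $X$. Then $U'_{\bar K}$ is tame at infinity, hence trivial by Riemann–Hurwitz. So over $\mathbb A^1_K$, the cover $U'$ is the pullback of its restriction to the zero section. This isomorphism extends to $\mathbb A^1_X$ by normality.

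**Finiteness.** Let $S=\operatorname{Spec}k$. If $\ell\ne\operatorname{char}k$, use Lemma 4.1(2) and the finiteness of étale cohomology. Suppose $\ell=p=\operatorname{char}k$. For a finitely generated field $K/k$, put
$$h^i(K)=\varinjlim_Y H^i(Y,\mathbb F_p),$$
where $Y$ runs over the proper models of $K$. Proposition 4.3 and purity give
$$h^i(k(X))=\varinjlim_{U\subset X}H^i_t(U/k,\mathbb F_p)=H^i_t(X/k,\mathbb F_p).$$
In particular, if $L$ has a smooth proper model, then $h^*(L)$ is the étale cohomology of that model, and is finite.

Let $K=k(X)$. By de Jong [dJ, Theorem 7.3], there are a finite extension $L/K$ with a smooth projective model, and a finite group $G\subset\operatorname{Aut}(L/K)$, such that $L^G/K$ is purely inseparable.

For any finite extension of function fields, flattening shows that the normalizations of models of the smaller field are cofinal among the models of the larger one. Hence $h^*(K)=h^*(L^G)$, by topological invariance of étale cohomology. It remains to show that finiteness of $h^*(L)$ implies finiteness of $h^*(L^G)$. We adapt the argument of Smith and Floyd [Br, Ch. III].

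Let $Y$ run over the normal projective models of $L^G$. Let $\rho:Y_L\to Y$ be the normalization in $L$, and put $\mathcal A=\rho_*\mathbb F_p$. The group $G$ acts transitively on geometric fibres, so $\mathcal A^G=\mathbb F_p$. For a compatible system of sheaves on the $Y$, write $h^i$ for the colimit of their cohomology. It vanishes for $i>2\dim X$, and $h^i(\mathcal A)=h^i(L)$.

Suppose first that $G=\langle g\rangle$ has order $p$, and put $\delta=1-g$. Let $\Phi\subset Y$ be the image of the fixed locus. For $1\le a\le p-1$ there are exact sequences, compatible as $Y$ varies,
$$0\to\delta^{p-a}\mathcal A\to\mathcal A\to\delta^a\mathcal A\oplus\mathbb F_{p,\Phi}\to0 .$$
The last map is given by $\delta^a$ and by restriction to the fixed locus. Exactness is checked on the stalks of $\mathcal A$, which are $\mathbb F_p[\delta]/\delta^p$ off $\Phi$ and $\mathbb F_p$ on $\Phi$. We get exact sequences
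$$h^i(L)\to h^i(\delta^a\mathcal A)\oplus h^i(\mathbb F_{p,\Phi})\to h^{i+1}(\delta^{p-a}\mathcal A).$$
By descending induction on $i$, all the groups $h^i(\delta^a\mathcal A)$ are finite. The sequence $0\to\mathbb F_p\to\mathcal A\to\delta\mathcal A\to0$ now shows that $h^*(L^G)$ is finite.

The case of a $p$-group follows by induction on its order. In general, let $H\subset G$ be a Sylow $p$-subgroup. Averaging over $G/H$ splits $\mathcal A^G\subset\mathcal A^H$, compatibly in $Y$. So $h^*(L^G)$ is a summand of the finite group $h^*(L^H)$. ∎

## 7. Proof of Theorem D

### The sheaf $\mathcal O^+$

Put $V=K^\circ$ and choose a pseudo-uniformizer $\varpi$. By lifting its reduction modulo $\varpi$, write $\mathfrak X$ as the completion of a smooth affine $V$-scheme $Z$. Let $Y$ run over the blow-ups of $Z$ in finitely generated ideals containing a power of $\varpi$. The ringed space $(\mathfrak X_\eta,\mathcal O^+)$ is the limit of the completions $\widehat Y$ [Sch, Theorem 2.22]. So we must show that $\varinjlim H^i(\widehat Y,\mathcal O)=0$ for $i>0$.

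Each $Y$ is flat and of finite type over $V$, hence finitely presented [St, Tag 053E]. So $Y\to Z$ descends to a projective map $Y_0\to Z_0$ over a finitely generated subring $A\subset V$ containing $\varpi$. We may take $Z_0$ smooth and affine, $Y_0$ flat over $A$, and the map an isomorphism over $A[1/\varpi]$.

The cone of $\mathcal O(Z_0)\to R\Gamma(Y_0,\mathcal O)$ is killed by a power of $\varpi$. By base change the same holds for $Y\to Z$. Derived $\varpi$-completion leaves this cone unchanged, so $H^i(Y,\mathcal O)=H^i(\widehat Y,\mathcal O)$ for $i>0$.

Let $\alpha$ be a class in this group. After enlarging $A$, it comes from $Y_0$. Apply Theorem 3.1 to $B=\operatorname{Spec}A$, a dense regular open $X\subset\operatorname{Spec}A[1/\varpi]$, and $U=(Z_0)_X$. We obtain a $U$-modification $T$, dominating $Y_0$ and some $(Z_0)_{B'}$, on which $\alpha$ comes from $(Z_0)_{B'}$.

By the valuative criterion, $\operatorname{Spec}V\to B$ lifts to $B'$. On $T\times_{B'}\operatorname{Spec}V$, the class $\alpha$ comes from the affine scheme $Z$, and so vanishes. This scheme is proper over $Z$, and is isomorphic to it over $K$. It is therefore dominated by a blow-up in our system [St, Tag 081T]. ∎

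### Cdh cohomology

**Lemma 7.1.** *Let $X$ be regular noetherian, $D\subset X$ a regular effective Cartier divisor, and $U=X\setminus D$. For $Y\in M(X,U)$, let $E_Y$ be the reduced preimage of $D$. Then $H^*(D,\mathcal O)=\varinjlim H^*(E_Y,\mathcal O)$.*

*Proof.* By the Leray spectral sequence, we may assume $X=\operatorname{Spec}A$ is local and $D=V(f)$, with $f$ a regular parameter. Let $\mathfrak Y=\varprojlim Y$. Its structure sheaf is integrally closed in $\mathcal O[1/f]$, since finite modifications belong to the system.

For $n$ invertible in $A$, the ring $A'=A[z]/(z^n-f)$ is regular. Let $\mathcal N$ be the integral closure of $\mathcal O_{\mathfrak Y}$ in $\mathcal O_{\mathfrak Y}[1/f]\otimes_AA'$. By flattening, every modification of $\operatorname{Spec}A'$ which is an isomorphism away from $z=0$ is dominated by one that is finite over some $Y$. So Theorem A for $A'$ gives $R\Gamma(\mathfrak Y,\mathcal N)=A'$.

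Integral closure commutes with étale base change. Hence $\mathcal N$ is $\mu_n$-stable, that is, $\mathbb Z/n$-graded. Its part of degree $-1$ is $z^{-1}\mathcal I_n$, where
$$\mathcal I_n=\{g\in\mathcal O_{\mathfrak Y}: g^n\in f\mathcal O_{\mathfrak Y}\}.$$
The part of degree $-1$ of $A'$ is $z^{-1}fA$. Thus $R\Gamma(\mathfrak Y,\mathcal I_n)=fA$. The increasing union of the $\mathcal I_n$ is the radical of $f\mathcal O_{\mathfrak Y}$. Together with Theorem A, this gives $R\Gamma(\mathfrak Y,\mathcal O/\sqrt{f\mathcal O})=A/f$. ∎

For a quasi-compact quasi-separated scheme $T$, let $C(T)$ be the cone of $R\Gamma(T,\mathcal O)\to R\Gamma_{\mathrm{cdh}}(T,\mathcal O)$. It is a Nisnevich sheaf, is uniformly bounded below, and commutes with filtered colimits of rings. It vanishes on henselian valuation rings, which are cdh-local, and hence on all valuation rings.

By [EHIK, Theorem 3.3.4], a cdh sheaf commuting with filtered colimits of rings satisfies Milnor excision provided it does so for the squares $V=V_{\mathfrak p}\times_{k(\mathfrak p)}V/\mathfrak p$, with $V$ a henselian valuation ring. This applies to $R\Gamma_{\mathrm{cdh}}(-,\mathcal O)$. So $C$ satisfies Milnor excision.

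It suffices to prove $C(X)=0$ when $X=\operatorname{Spec}A$ is regular local. We use induction on $d=\dim A$, the case $d=0$ being clear. Let $k$ be the residue field and $U$ the punctured spectrum. For $Y\in M(X,U)$, let $E_Y$ be the reduced closed fibre.

By Lemma 4.2, a local ring of $\varprojlim Y$ is the fibre product of a local ring of $U$ and a valuation ring over a field. So $C$ vanishes on it, by induction and Milnor excision. The local rings of $\varprojlim E_Y$ are valuation rings, by the same lemma. Zariski descent and continuity now give
$$\varinjlim C(Y)=\varinjlim C(E_Y)=0.$$

Theorem A therefore gives $\varinjlim R\Gamma_{\mathrm{cdh}}(Y,\mathcal O)=A$. Lemma 7.1, applied to the blow-up of the closed point, gives
$$\varinjlim R\Gamma_{\mathrm{cdh}}(E_Y,\mathcal O)=R\Gamma(\mathbb P^{d-1}_k,\mathcal O)=k.$$
Finally, take the colimit of the cdh descent squares for the covers $Y\sqcup\operatorname{Spec}k\to X$. This gives $R\Gamma_{\mathrm{cdh}}(X,\mathcal O)=A\times_kk=A$. ∎

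## References

* [Am] G. Amazeen, *Higher direct images of the structure sheaf over a Dedekind domain*, arXiv:2602.13881.
* [AM] M. Artin, B. Mazur, *Etale homotopy*, Lecture Notes in Math. 100.
* [Br] G. Bredon, *Introduction to compact transformation groups*, Academic Press, 1972.
* [CR1] A. Chatzistamatiou, K. Rülling, *Higher direct images of the structure sheaf in positive characteristic*, Algebra Number Theory 5 (2011).
* [CR2] A. Chatzistamatiou, K. Rülling, *Vanishing of the higher direct images of the structure sheaf*, Compos. Math. 151 (2015).
* [CSST] D. Carchedi, S. Scherotzke, N. Sibilla, M. Talpo, *On the profinite homotopy type of log schemes*, arXiv, 2019.
* [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
* [EHIK] E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly, *Cdh descent, cdarc descent, and Milnor excision*, Math. Ann. 379 (2021).
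* [Fu] W. Fulton, *Intersection theory*, Springer.
* [Gr] A. Grothendieck, *Les schémas de Hilbert*, Séminaire Bourbaki 221.
* [HS] K. Hübner, A. Schmidt, *The tame site of a scheme*, Invent. Math. 223 (2021).
* [Hü] K. Hübner, *The adic tame site*, Doc. Math. 26 (2021).
* [Il] L. Illusie, *An overview of the work of K. Fujiwara, K. Kato, and C. Nakayama on logarithmic étale cohomology*, Astérisque 279 (2002).
* [IY] S. Ishii, K. Yoshida, *On vanishing of higher direct images of the structure sheaf*, arXiv:2410.15282.
* [Ka] K. Kato, *Toric singularities*, Amer. J. Math. 116 (1994).
* [Ko] S. Kovács, *Rational singularities*, arXiv:1703.02269.
* [Me] A. Merici, *Motivic $p$-adic tame cohomology*, arXiv:2408.02499.
* [MRS1] A. Merici, K. Rülling, S. Saito, *A construction of tame sheaves and tame de Rham–Witt cohomology*, arXiv:2605.20858.
* [MRS2] A. Merici, K. Rülling, S. Saito, *Birational and $\mathbf A^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields*, arXiv:2605.22046.
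* [Sch] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
* [St] *The Stacks project*.
* [Te] M. Temkin, *Relative Riemann–Zariski spaces*, Israel J. Math. 185 (2011).
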